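\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mcZ}{\mathcal{Z}}
\newcommand{\del}{\partial}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Commuting real-analytic vector fields on the seven-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We construct two real-analytic vector fields on the standard seven-sphere that commute and are linearly independent at every point. This settles, in the real-analytic category, the question whether a sphere can have rank larger than one in the sense of Milnor. The vector fields are tangent to the fibres of an analytic map $S^7\to S^3$, whose general fibre is a four-torus and which has nodal fibres over a chain of five circles. We prove in general that a smooth torus fibration with such singularities can be made analytic, together with an action by fibrewise translations. As a consequence we obtain an analytic foliation of $S^7$ by flat surfaces.
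\end{abstract}

\tableofcontents

\addcontentsline{toc}{section}{Introduction}
\section*{Introduction}

The \textsl{rank} of a closed manifold, a notion due to Milnor, is the largest number of commuting vector fields on it that are everywhere linearly independent. Equivalently, it is the largest $k$ for which $\R^k$ acts locally freely (see \cite{Lima,Thomas}). Without commutativity the corresponding number was determined for all spheres by Adams \cite{Adams}. With commutativity much less is known. Lima \cite{Lima} proved in 1965 that $S^3$ has rank one, and the question whether any sphere has larger rank dates from that time. Rosenberg, Roussarie and Weil \cite{RRW} went on to classify the closed orientable three-manifolds of rank two. These arguments belong to the theory of foliations of codimension one, and do not apply to two vector fields on a sphere of higher dimension. In the other direction, Bredon \cite{Bredon} and Turiel and Wasserman \cite{TW} found manifolds of unexpectedly large rank by means of free torus actions and mapping tori. Neither construction can produce a sphere of rank two. The sphere would be simply connected, and it is classical that a two-torus does not act locally freely on any sphere.

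\medskip
Our subject is the real-analytic form of the question. Analyticity is a serious restriction in problems of this type. For example, $S^3$ carries the smooth Reeb foliation, while Haefliger \cite{Haefliger} showed that no closed simply connected manifold has an analytic foliation of codimension one. In higher codimension Thurston's theorem \cite{Thurston} provides many smooth foliations by surfaces, but it rests on compactly supported modifications and gives neither analytic foliations nor actions. One also cannot simply patch local torus actions with cut-off functions. If an analytic vector field on a connected manifold has a $2\pi$-periodic flow on some open set, then its flow is $2\pi$-periodic everywhere.

\medskip
We show that the round seven-sphere nevertheless admits an analytic, locally free action of $\R^2$. To this end we construct a map $S^7\to S^3$ whose general fibre is a four-torus, and whose singular fibres are products of a nodal torus and a two-torus. The fibrewise translations have nontrivial monodromy around the singular fibres, so they do not form a torus action. They do give rise to an analytic action of $\R^4$ all of whose orbits have dimension at least two. Because the base has dimension only three, we can select from it two vector fields that are independent everywhere. We have found no earlier example in the literature of an analytic locally free $\R^2$-action on a sphere. Our result is confined to dimension seven, which is the lowest possible one, and it does not determine the exact rank of $S^7$.

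\medskip
The construction combines several known ideas. Fibrations by two-tori with nodal fibres, including one of $S^4$, were studied by Matsumoto \cite{Matsumoto}. We describe such a fibre as a circle bundle that degenerates in codimension three, following Gross \cite{Gross}, who also varies the discriminant by moving the degeneracy locus. The behaviour of our action at a node is that of a focus-focus point of an integrable system \cite{Zung}. Fibre products of Hopf maps are familiar from toric hyperk\"ahler geometry \cite{BD}. Finally, we use the identification of the moment-angle manifold of a pentagon with a connected sum of five copies of $S^3\times S^4$ \cite{McGavran,LdM}. The step that leads from there to a sphere is the following. We spread five singular orbits of a torus action out into five circles of nodal fibres, and let neighbouring circles pass through each other. Each crossing performs a surgery that removes one of the five summands.

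\medskip
\noindent\textbf{Organization:} Section 1 introduces nodal torus fibrations and states the main theorem with its consequences. Section 2 shows that every nodal torus fibration over $S^3$ can be made analytic and carries commuting analytic vector fields. Section 3 constructs such a fibration on the standard $S^7$. An elementary classification of certain torus actions is deferred to the appendix.

\section{Nodal torus fibrations}

\subsection{Definitions and examples}

Throughout, \textsl{analytic} means real-analytic, and $S^1=\R/2\pi\Z$ acts on $\C^2$ by scalar multiplication. Let
\begin{align*}
h:\C^2\to\C\times\R=\R^3,\qquad h(z,w)=(2z\bar w,\,|z|^2-|w|^2)
\end{align*}
be the Hopf map. On $\C^2\setminus 0$ put $\alpha:=\mathrm{Im}\langle dx,x\rangle/|x|^2$, where the Hermitian product is linear in its first entry. We will use four standard facts, each of which is a direct computation.
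\begin{itemize}
\item[(H1)] We have $|h(x)|=|x|^2$, and $h:\C^2\setminus0\to\R^3\setminus0$ is a principal circle bundle with connection form $\alpha$. In particular $d\alpha$ is a pull-back by $h$.
\item[(H2)] The horizontal lift of $w\in\R^3$ at $x\neq0$ is $L_w=(d_xh)^T(w)/4|x|^2$. Hence $|x|^2L_w$ is bilinear in $(w,x)$.
\item[(H3)] For $w\neq0$ the real quadratic form $w\cdot h$ has signature $(2,2)$.
\item[(H4)] If $x,y\neq0$ and $\langle x,y\rangle=0$, then $h(x)$ and $h(y)$ point in opposite directions.
\end{itemize}

\begin{defn}
An \textsl{affine torus bundle} is a proper submersion $f:M\to B$ with connected fibres, together with a vector bundle $\mfa$ on $B$ and an isomorphism $f^\ast\mfa\to\mathrm{Ker}(df)$. We require that for every $b\in B$, the vector fields on $f^{-1}(b)$ defined by the elements of $\mfa_b$ commute. They are called the \textsl{translation fields}.
\end{defn}

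\noindent The group $\mfa_b$ acts transitively on the fibre, and its stabilizer is a lattice $\Gamma_b$. By the implicit function theorem these lattices form a local system $\Gamma$, and $\mfa$ is the flat bundle $\Gamma_\R:=\Gamma\otimes\R$. An affine torus bundle is therefore the same as a torsor under the bundle of groups $\Gamma_\R/\Gamma$. This holds both in the smooth and in the analytic category.

\begin{ex}\label{ex:model}
Let $\gamma:S^1\to\R^3$ be an analytic embedding with image $K$, and let $\nu$ be an open tubular neighbourhood of $K$. Let $\Lambda$ be a local system of lattices of rank $r$ on $\nu$. Suppose that we are given a primitive section $v$ of $\Lambda$ and a surjective homomorphism $\chi:\Lambda\to\Z$ with $\chi(v)=0$. On the torus bundle $Y:=\Lambda_\R/2\pi\Lambda$ the section $v$ generates a free circle action, and $\chi$ induces an invariant map $\theta:Y\to S^1$. Writing $b\in\nu$ for the base point of $y\in Y$, we define
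\begin{align}\label{eq:model}
N:=\{(y,x)\in Y\times\C^2\ |\ h(x)=b-\gamma(\theta(y))\}/S^1,\qquad f[y,x]:=b,
\end{align}
where $S^1$ acts diagonally. The equation is submersive in $b$, so $N$ is an analytic manifold of dimension $r+3$. The critical set of $f$ is $\{x=0\}$, which is a bundle of $(r-2)$-tori over $K$.

For $s\in(\Lambda_\R)_b$ consider the vector field
\begin{align}\label{eq:hat}
\widehat s:=\big(s,\,-\chi(s)L_{\gamma'(\theta)}\big)
\end{align}
on $Y_b\times(\C^2\setminus0)$. It preserves the equation in (\ref{eq:model}) and is $S^1$-invariant, so it descends to $f^{-1}(b)\cap\{x\neq0\}$. These vector fields commute, because with $\xi:=-L_{\gamma'(\theta)}$ we have
\begin{align*}
[\widehat s,\widehat{s'}]=\chi(s')\chi(s)\,\del_\theta\xi-\chi(s)\chi(s')\,\del_\theta\xi=0.
\end{align*}
They make $N^\ast:=f^{-1}(\nu\setminus K)$ into an analytic affine torus bundle. We call $N$ a \textsl{nodal model}.
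\end{ex}

\begin{defn}\label{def:nodal}
A \textsl{nodal torus fibration of rank $r$} is a smooth map $f:M\to S^3=\R^3\cup\{\infty\}$ from a closed $(r+3)$-manifold, together with an analytic link $K\subset\R^3$ and the structure of a smooth affine torus bundle over $S^3\setminus K$. We require that over a tubular neighbourhood of each component of $K$ there is a fibre-preserving diffeomorphism to a nodal model, which takes translation fields to translation fields.
\end{defn}

\subsection{The main result}

\begin{thm}\label{thm:main}
On the round sphere $S^7$ there exist an analytic map $f:S^7\to S^3$ and commuting analytic vector fields $A_1,\ldots,A_4$, annihilated by $df$, with the following properties.
\begin{itemize}
\item[1)] The critical values of $f$ form a link $K$ with five components. The critical set $\Sigma$ is a bundle of two-tori over $K$, and the fibres over $S^3\setminus K$ are four-tori.
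\item[2)] The vector fields $A_j$ are linearly independent outside $\Sigma$, and they span a two-plane at each point of $\Sigma$.
\item[3)] There are analytic functions $c_{kj}$ on $S^3$ such that
\begin{align*}
X_k:=\sum_{j=1}^4(c_{kj}\circ f)\,A_j,\qquad k=1,2,
\end{align*}
commute and are linearly independent at every point of $S^7$.
\end{itemize}
\end{thm}

\subsection{Applications}

\begin{cor}
The group $\R^2$ acts analytically and locally freely on $S^7$, and on no sphere of smaller positive dimension.
\end{cor}
\begin{proof}
The action is generated by $X_1$ and $X_2$. Among $S^1,\ldots,S^6$ only $S^3$ has two independent vector fields \cite{Adams}, and $S^3$ has rank one \cite{Lima}.
\end{proof}

\begin{cor}
There is an analytic foliation of $S^7$ by surfaces whose leaves are flat planes, cylinders or tori, and which has three generically independent analytic first integrals.
\end{cor}
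\begin{proof}
Take the orbits of the action, with the leafwise metric in which $X_1,X_2$ are orthonormal. Every analytic function on $S^3$ pulls back by $f$ to a first integral.
\end{proof}

\begin{rem}
By \cite{Adams}, a sphere of rank at least two has dimension $4k+3$. We do not know whether analytic examples exist for $k\geq2$.
\end{rem}

\section{Analytic structures}

In this section the topology of the total space plays no role. We show that the smooth data of Def.\ref{def:nodal} always lead to analytic vector fields.

\subsection{Affine torus bundles}

We rely on the following classical results.

\begin{thm}[Cartan \cite{Cartan}, Grauert \cite{Grauert}]\label{thm:CG}
On a second countable analytic manifold, the sheaf of analytic sections of an analytic vector bundle is generated by its global sections and has no cohomology in positive degrees. Two such manifolds that are smoothly diffeomorphic are analytically diffeomorphic.
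\end{thm}

\begin{lem}\label{lem:torsor}
Let $\Gamma$ be a local system of lattices on an analytic manifold $B$.
\begin{itemize}
\item[i)] Every smooth $\Gamma_\R/\Gamma$-torsor is isomorphic to an analytic one.
\item[ii)] Every smooth isomorphism between analytic $\Gamma_\R/\Gamma$-torsors is isotopic, through smooth isomorphisms, to an analytic one.
\end{itemize}
\end{lem}
\begin{proof}
In either category let $\mathcal E$ and $\mathcal T$ be the sheaves of sections of $\Gamma_\R$ and $\Gamma_\R/\Gamma$. There is an exact sequence $0\to\Gamma\to\mathcal E\to\mathcal T\to0$. The sheaf $\mathcal E$ has no higher cohomology, by partitions of unity in the smooth case and by Thm.\ref{thm:CG} in the analytic case. So in both cases
\begin{align*}
H^1(B,\mathcal T)\cong H^2(B,\Gamma),\qquad H^0(B,\mathcal T)/\exp H^0(B,\mathcal E)\cong H^1(B,\Gamma),
\end{align*}
compatibly with the passage from analytic to smooth sections. The first isomorphism proves i). It also shows that the two torsors in ii) are related by some analytic isomorphism $\psi$. The given smooth isomorphism differs from $\psi$ by a smooth section of $\Gamma_\R/\Gamma$. After changing $\psi$ by an analytic section with the same class in $H^1(B,\Gamma)$, this difference has the form $\exp(s)$. The sections $\exp(\lambda s)$, $0\leq\lambda\leq1$, give the isotopy.
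\end{proof}

\subsection{Nodal fibres}

The translation fields (\ref{eq:hat}) blow up along the critical set. We remedy this by a change of time in one direction.

Let $N$ be a nodal model as in Ex.\ref{ex:model}. Applying Thm.\ref{thm:CG} to the bundle $\mathrm{Ker}(\chi)$, we find an analytic section $e$ of $\Lambda_\R$ over $\nu$ with $\chi(e)=1$. Put $\rho:=|x|^2$, and define
\begin{align}\label{eq:a}
a(s_0+ce):=\widehat{s_0}+c\,\rho\,\widehat e,\qquad s_0\in\mathrm{Ker}(\chi),\ c\in\R.
\end{align}

\begin{lem}\label{lem:time}
Formula (\ref{eq:a}) defines an analytic bundle map $a:f^\ast\Lambda_\R\to TN$ on all of $N$, with $df\circ a=0$. It has the following properties.
\begin{itemize}
\item[i)] The map $a$ is injective where $x\neq0$. Where $x=0$, its kernel is the plane spanned by $v$ and $e$.
\item[ii)] There are a fibre-preserving analytic diffeomorphism $\Psi$ of $N^\ast$ and an analytic automorphism $R$ of $\Lambda_\R|_{\nu\setminus K}$ such that $\Psi_\ast a(s)=\widehat{Rs}$ for all $s$. Moreover, $\Psi$ is isotopic to the identity through fibre-preserving diffeomorphisms.
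\end{itemize}
\end{lem}
\begin{proof}
For $s_0\in\mathrm{Ker}(\chi)$ we have $\widehat{s_0}=(s_0,0)$, which is analytic everywhere. By (H2) the vector field $\rho\widehat e$ extends analytically across $\{x=0\}$ and vanishes there. Before passing to the quotient by $S^1$, the $\C^2$-component of $a(s)$ is horizontal, while that of the generator of $S^1$ is vertical. So if $x\neq0$, then $a(s)$ vanishes in the quotient only if its $Y$-component $s_0+c\rho e$ is zero, that is, if $s=0$. If $x=0$ then $a(s)=(s_0,0)$ and the generator of $S^1$ is $(v,0)$. This proves i).

On the fibre over $b\notin K$ we have $\rho=|b-\gamma(\theta)|$, a positive function of $\theta$ alone. Define
\begin{align*}
\kappa(b):=2\pi\Big(\int_0^{2\pi}\frac{d\vartheta}{|b-\gamma(\vartheta)|}\Big)^{-1},\qquad
g(b,\theta):=\int_0^\theta\Big(\frac{\kappa(b)}{|b-\gamma(\vartheta)|}-1\Big)d\vartheta.
\end{align*}
Both functions are analytic for $b\notin K$, and $g$ is $2\pi$-periodic in $\theta$. For $0\leq\lambda\leq1$ let $\Psi^\lambda$ move each point of $N^\ast$ along the flow of $\widehat e$ for time $\lambda g(b,\theta)$. In a given fibre, $\Psi^\lambda$ translates each level set of $\theta$ onto another one. The induced map $\theta\mapsto\theta+\lambda g(b,\theta)$ of the circle has degree one and derivative $1-\lambda+\lambda\kappa/\rho>0$. Hence every $\Psi^\lambda$ is an analytic diffeomorphism.

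Put $\Psi:=\Psi^1$. Since $\widehat{s_0}$ annihilates $g$ and commutes with $\widehat e$, we have $\Psi_\ast\widehat{s_0}=\widehat{s_0}$. Since $\widehat e\cdot g=\kappa/\rho-1$, we have $\Psi_\ast(\rho\widehat e)=\kappa\widehat e$. So ii) holds with $R(s_0+ce):=s_0+c\kappa e$.
\end{proof}

\subsection{A criterion for analytic actions}

\begin{thm}\label{thm:criterion}
Let $f:M\to S^3$ be a nodal torus fibration of rank $r\geq3$. Then $M$ has an analytic structure, compatible with its smooth structure, for which $f$ is analytic and the following holds.
\begin{itemize}
\item[1)] There are commuting analytic vector fields $A_1,\ldots,A_r$, annihilated by $df$. They are independent at the regular points of $f$ and span an $(r-2)$-plane at its critical points.
\item[2)] There are $r-2$ linear combinations of the $A_j$, with coefficients that are pull-backs of analytic functions on $S^3$, which commute and are everywhere independent.
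\end{itemize}
\end{thm}
\begin{proof}
\textsl{Step 1: the analytic structure.} Let $K_i$ be the components of $K$. Choose tubular neighbourhoods $\nu_i$ with disjoint closures, and identify $f^{-1}(\nu_i)$ with a nodal model $N_i$. We attach a subscript $i$ to the objects of Lem.\ref{lem:time}. By Lem.\ref{lem:torsor}i) we can give $M^\ast:=f^{-1}(S^3\setminus K)$ the structure of an analytic $\Gamma_\R/\Gamma$-torsor.

Over $\nu_i\setminus K_i$ the identity is a smooth isomorphism from the analytic torsor $N_i^\ast$ to the analytic torsor $M^\ast$. By Lem.\ref{lem:torsor}ii) it is isotopic to an analytic isomorphism $\Theta_i$. Glue each $N_i$ to $M^\ast$ by $\Phi_i:=\Theta_i\circ\Psi_i$. The gluing takes place over an open cover of the base, so the result is a Hausdorff analytic manifold $M'$ with an analytic map to $S^3$.

Let $\Phi_i^\lambda$ be a fibre-preserving isotopy from the identity to $\Phi_i$. Let $\beta_i:\nu_i\to[0,1]$ be a smooth function that vanishes near $K_i$ and equals one outside a compact subset of $\nu_i$. Define a map $M'\to M$ to be $m\mapsto\Phi_i^{\beta_i(f(m))}(m)$ on $N_i$, understood as the identity over $K_i$, and to be the identity on the rest of $M^\ast$. This is a diffeomorphism over $S^3$. We may therefore replace $M$ by $M'$.

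\medskip
\textsl{Step 2: the vector fields $A_j$.} By Lem.\ref{lem:time}ii), the assignment $s\mapsto(\Phi_i)_\ast a_i(s)$ is an analytic isomorphism from $(\Lambda_i)_\R$ to $\Gamma_\R$ over $\nu_i\setminus K_i$. We use it to glue these bundles to an analytic vector bundle $\mfa$ of rank $r$ on all of $S^3$. The maps $a_i$ and the translation fields of $M^\ast$ then combine to an analytic bundle map
\begin{align*}
a:f^\ast\mfa\to TM,\qquad df\circ a=0.
\end{align*}
For any two sections $s,s'$ of $\mfa$ the vector fields $a(s)$ and $a(s')$ commute. Indeed, on the dense open set $M^\ast$ they are tangent to the fibres and restrict to translation fields on each fibre.

Every smooth section of $\mfa$ is a uniform limit of analytic ones. To see this, choose finitely many analytic sections that generate $\mfa$ (Thm.\ref{thm:CG}), write the given section as a combination of them with smooth coefficients, and approximate the coefficients by polynomials on $S^3\subset\R^4$. Every real vector bundle on $S^3$ is smoothly trivial, since $\pi_2(O(r))=0$. So $\mfa$ has an analytic frame, and its image under $a$ gives $A_1,\ldots,A_r$. Statement 1) now follows from Lem.\ref{lem:time}i).

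\medskip
\textsl{Step 3: selecting independent vector fields.} Along $K_i$ the sections $v_i$ and $e_i$ span a trivial subbundle $\mathfrak k\subset\mfa|_{K_i}$ of rank two. It is the kernel of $a$ at all critical points over $K_i$. A complement of $\mathfrak k$ is an orientable bundle over a circle, so it has a frame. In the trivialization of $\mfa$ these frames form a map from $K$ to the Stiefel manifold of $(r-2)$-frames in $\R^r$. That manifold is homotopy equivalent to $SO(r)/SO(2)$, which is simply connected. The map is thus null-homotopic, and by the homotopy extension property it extends to $S^3$.

We obtain sections $s_1,\ldots,s_{r-2}$ of $\mfa$ that are everywhere independent, and independent modulo $\mathfrak k$ along $K$. Both conditions are $C^0$-open, so we may take the sections analytic. The vector fields $a(s_1),\ldots,a(s_{r-2})$ satisfy 2).
\end{proof}

\section{Proof of the main result}

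In view of Thm.\ref{thm:criterion}, it remains to find a nodal torus fibration of rank four on a manifold diffeomorphic to $S^7$. It will be one end of an explicit cobordism. All indices in this section lie in $\Z/5$.

\subsubsection*{Five growing circles}

Let $p_0,\ldots,p_4\in\R^3$ be the consecutive vertices of a plane regular pentagon $\Pi$ with sides of length $2$. Let $d_i:=\frac12(p_{i+1}-p_i)$, a unit vector. The diagonals of $\Pi$ are longer than $3$, and so is the distance from a vertex to the opposite side.

Let $u_i:S^1\to S^2$ be a constant-speed parametrization of a round circle on the unit sphere that passes through $d_i$ and $-d_{i-1}$. The tangent line of $u_i$ at $d_i$ and the tangent line of $u_{i+1}$ at $-d_i$ are both perpendicular to $d_i$, and we require that they are not parallel. A circle through two given points is determined by its tangent line at either one of them, so a generic choice satisfies all five conditions.

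We think of $p_i+tu_i(S^1)$ as a circle that grows with $t\geq0$. Two neighbouring circles meet at the zeros of
\begin{align}\label{eq:F}
F_i(t,\theta,\theta'):=2d_i+t\big(u_{i+1}(\theta')-u_i(\theta)\big).
\end{align}
For $t\leq1$ there is exactly one zero. It is given by $t=1$, $u_i(\theta)=d_i$ and $u_{i+1}(\theta')=-d_i$. The partial derivatives of $F_i$ at this zero are $-2d_i$, $-u_i'$ and $u_{i+1}'$, so $F_i$ is a local diffeomorphism there. By compactness we can fix $\tau\in(1,\frac54)$ such that no $F_i$ has another zero with $t\leq\tau$. The five circles
\begin{align*}
K_i:=p_i+\tau u_i(S^1)
\end{align*}
are then pairwise disjoint. We denote their union by $K$.

\subsubsection*{The cobordism}

Choose smooth functions $\phi_i:\R^3\to[0,1]$ that equal one on $\{|b-p_i|\leq\frac54\}$ and are supported in $\{|b-p_i|\leq\frac32\}$. We call $i$ \textsl{active} at $b$ if $b\in\mathrm{supp}(\phi_i)$. At most two indices are active at any point, and if there are two then they are consecutive. For $t\in[0,\tau]$, $b\in\R^3$ and $x_0,\ldots,x_4\in\C^2$ we consider the five equations
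\begin{align}\label{eq:W}
h(x_i)=b-p_i-t\,\phi_i(b)\,u_i(\theta_i),\qquad\text{where}\quad\theta_i:=\arg\langle x_{i+2},x_{i+3}\rangle.
\end{align}
They are to be read as follows. If $i$ is inactive the last term is omitted, and then $x_i\neq0$. If $i$ is active, then $i+2$ and $i+3$ are inactive and $b$ does not lie on the segment $[p_{i+2},p_{i+3}]$. By (H4) the angle $\theta_i$ is therefore defined. Note that
\begin{align}\label{eq:zero}
x_i=0\quad\Longleftrightarrow\quad i\text{ is active and }b=p_i+tu_i(\theta_i),
\end{align}
and that $\phi_i=1$ near $b$ in this case, since $\tau<\frac54$.

The circle acts freely on the set of solutions by multiplying all $x_i$ by the same scalar. For $|b|$ large, the four angles $\arg\langle x_i,x_0\rangle$ with $i\neq0$ identify the quotient with a trivial bundle of four-tori over $(t,b)$-space. We use this trivialization to extend it over $b=\infty$. The result is a compact space $W$ with a map $(t,b):W\to[0,\tau]\times S^3$. We write $M_0$ and $M_\tau$ for its levels $t=0$ and $t=\tau$.

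\begin{lem}\label{lem:morse}
The space $W$ is a smooth eight-dimensional cobordism from $M_0$ to $M_\tau$. The function $t$ has exactly five critical points on $W$. They lie on the level $t=1$, and are non-degenerate of index four.
\end{lem}
\begin{proof}
Work near a point of $W$ with $b\neq\infty$, and let $I$ be the set of indices that are active there. The solutions of the equations with $i\notin I$, taken modulo $S^1$, form a bundle of tori of dimension $4-|I|$ over $(t,b)$-space. The angles $\theta_i$ with $i\in I$ are part of a system of coordinates on these tori. In the variables consisting of $t$, $b$, these angular coordinates and $(x_i)_{i\in I}$, the space $W$ is cut out by the equations with $i\in I$.

If $x_i\neq0$ then the $i$-th equation is submersive in $x_i$, a variable that does not occur in the other equation. If $x_i=0$ then it is submersive in $b$, by (\ref{eq:zero}). So at a point where at most one $x_i$ vanishes, $W$ is smooth of dimension eight and $t$ is a submersion.

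Suppose that two of the $x_i$ vanish. Then $I=\{i,i+1\}$ for some $i$, and the angular coordinates are exactly $\theta_i$ and $\theta_{i+1}$. Eliminating $b$ leaves the single equation
\begin{align}\label{eq:crossing}
h(x_i)-h(x_{i+1})=F_i(t,\theta_i,\theta_{i+1}).
\end{align}
Since $F_i$ has one zero, there is one such point for each $i$. Since $F_i$ is a local diffeomorphism at that zero, $W$ is smooth there and $x:=(x_i,x_{i+1})\in\C^4$ is a local coordinate. The variables $t,\theta_i,\theta_{i+1}$ differ from their values at $x=0$ by $O(|x|^2)$. Take the inner product of (\ref{eq:crossing}) with $d_i$. As $u_i'$ and $u_{i+1}'$ are perpendicular to $d_i$ at the zero of $F_i$, we get
\begin{align*}
t=1-\tfrac12\,d_i\cdot h(x_i)+\tfrac12\,d_i\cdot h(x_{i+1})+O(|x|^4).
\end{align*}
By (H3) the quadratic part has signature $(4,4)$.
\end{proof}

\subsubsection*{The two ends}

\begin{lem}\label{lem:top}
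The map $f:=b:M_\tau\to S^3$ is a nodal torus fibration of rank four with link $K$.
\end{lem}
\begin{proof}
Put $t=\tau$. Over $\R^3\setminus K$ all $x_i$ are nonzero by (\ref{eq:zero}), so $f$ is a submersion there. For such a point $b$ let $P_b$ be the set of solutions of (\ref{eq:W}), before dividing by $S^1$. The inactive coordinates range over a product of Hopf circles, and each active coordinate defines a circle bundle over this product. Hence $P_b$ is compact and connected, and the pull-backs $\alpha_i$ of $\alpha$ by the five coordinates $x_i$ form a coframe on it.

On $P_b$ the map $h(x_i)$ is either constant or factors through the circle-valued function $\theta_i$. So $d\alpha_i=0$ on $P_b$ by (H1), and the frame dual to $(\alpha_i)$ consists of commuting vector fields. Their sum generates the diagonal circle action. They therefore descend to the quotient and define an affine torus bundle over $\R^3\setminus K$, with $\mfa=\R^5/\R(1,\ldots,1)$. For large $|b|$ they are constant in the trivialization chosen above, so this structure extends over $\infty$.

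Now let $\nu$ be a tubular neighbourhood of $K_i$ on which $\phi_i=1$ and which misses the other components of $K$. The variable $x_i$ enters the other four equations only through $\theta_{i+2}$ and $\theta_{i+3}$, and the indices $i+2$ and $i+3$ are inactive on $\nu$. So we may consider the space $Y\to\nu$ of solutions $(x_j)_{j\neq i}$ of these four equations by themselves. By the argument just given it is an affine torus bundle of rank four, whose translation fields are dual to $(\alpha_j)_{j\neq i}$.

Along the fibres of $Y$ we have $d\theta_i=\alpha_{i+2}-\alpha_{i+3}$. The level sets of $\theta_i$ in a fibre are connected, since they are iterated circle bundles over a circle. As $\nu$ is homotopy equivalent to a circle, $Y$ has a smooth section on which $\theta_i=0$. Taking it as the origin identifies $Y$ with $\Lambda_\R/2\pi\Lambda$ for a local system $\Lambda$. Then $\theta_i$ becomes a homomorphism with connected kernel, so it is induced by a surjection $\chi:\Lambda\to\Z$. The diagonal circle acts freely by translations and preserves $\theta_i$, so it is generated by a primitive section $v$ with $\chi(v)=0$.

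With these identifications, the $i$-th equation of (\ref{eq:W}) exhibits $f^{-1}(\nu)$ as the nodal model (\ref{eq:model}) with $\gamma=p_i+\tau u_i$. On each regular fibre the vector fields (\ref{eq:hat}) satisfy $\alpha_i(\widehat s)=0$, and $\alpha_j(\widehat s)$ is constant for $j\neq i$. So they are the translation fields of $M_\tau$.
\end{proof}

At the other end there is a torus action. Let $T$ be the quotient of $(S^1)^5$ by the diagonal circle, and let $S^1_i\subset T$ be the image of the $i$-th factor.

\begin{defn}\label{def:pent}
A closed seven-manifold with a smooth $T$-action is called \textsl{pentagonal} if its orbit space is homeomorphic to $S^3$, the action is free outside five orbits $O_0,\ldots,O_4$, and $O_i$ has an invariant neighbourhood equivariantly diffeomorphic to $T\times_{S^1_i}\C^2$.
\end{defn}

\noindent At $t=0$ the equations (\ref{eq:W}) read $h(x_i)=b-p_i$. The torus $T$ acts on $M_0$ by rotating the $x_i$ separately, and $b:M_0\to S^3$ is the quotient map. Near the orbit over $p_i$ the coordinate $x_i$ provides a slice. So $M_0$ is pentagonal.

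Let $c:[0,1]\to X$ be a path from $O_i$ to $O_{i+1}$ in a pentagonal manifold $X$. The map
\begin{align*}
S^1_i\times S^1_{i+1}\times[0,1]\to X,\qquad(g,g',\lambda)\mapsto gg'c(\lambda)
\end{align*}
collapses the first circle at $\lambda=0$ and the second at $\lambda=1$. It thus defines a map $\sigma_i:S^3\to X$. If $X$ is simply connected then the homotopy class of $\sigma_i$ does not depend on $c$, because the orbits $O_i$ are connected.

\begin{lem}\label{lem:bottom}
The manifold $M_0$ is diffeomorphic to $\#^5(S^3\times S^4)$, and the classes of $\sigma_0,\ldots,\sigma_4$ form a basis of $H_3(M_0;\Z)$.
\end{lem}
\begin{proof}
By Prop.\ref{prop:unique} it suffices to prove this for one pentagonal manifold. Let $\ell_i$ be a nonzero affine function on the plane of $\Pi$ that vanishes on the side $E_i:=[p_i,p_{i+1}]$ and is non-negative on $\Pi$. The \textsl{moment-angle manifold} of the pentagon is
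\begin{align*}
\mcZ:=\{(y,z)\in\Pi\times\C^5\ |\ |z_i|^2=\ell_i(y)\text{ for all }i\}.
\end{align*}
It is a smooth intersection of quadrics, and it is diffeomorphic to $\#^5(S^3\times S^4)$ by the theorem of McGavran and L\'opez de Medrano (\cite{McGavran,LdM}, see also \cite[Sect.6]{BM}).

Let $(g_i)\in(S^1)^5$ act by $z_i\mapsto g_ig_{i+1}^{-1}z_i$. This identifies $T$ with the group of diagonal unitary matrices of determinant one. The action is free except over the vertices $p_i$, where $z_{i-1}=z_i=0$. There the stabilizer is $S^1_i$, and it acts by scalars on the slice with coordinates $(\bar z_{i-1},z_i)$. The orbits are separated by $y$ and $\zeta:=z_0\cdots z_4$. So the orbit space is
\begin{align*}
\{(y,\zeta)\in\Pi\times\C\ |\ |\zeta|^2=\ell_0(y)\cdots\ell_4(y)\},
\end{align*}
which is homeomorphic to $S^3$. Hence $\mcZ$ is pentagonal.

To compute $\sigma_i$, use the path over $E_i$ on which all $z_j$ are real and non-negative. The torus $S^1_i\times S^1_{i+1}$ rotates $z_{i-1}$ and $z_{i+1}$ independently and fixes $z_{i+2}$ and $z_{i+3}$. Therefore $\sigma_i$ is a homeomorphism onto
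\begin{align*}
S_i:=\{(y,z)\in\mcZ\ |\ y\in E_i,\ z_{i+2}>0,\ z_{i+3}>0\}.
\end{align*}
The sides $E_{j-1}$ and $E_{j+1}$ are disjoint, so we have maps $\pi_j:=(z_{j-1},z_{j+1}):\mcZ\to\C^2\setminus0$. The restriction of $\pi_i$ to $S_i$, followed by radial projection, is a homeomorphism onto $S^3$. For $j\neq i$ one component of $\pi_j$ is $z_{i+2}$ or $z_{i+3}$, which is positive on $S_i$. So $\pi_j|_{S_i}$ is null-homotopic. The maps $\pi_j$ thus induce a homomorphism $H_3(\mcZ;\Z)\to\Z^5$ that sends the classes $[S_i]$ to a basis. Since $H_3(\mcZ;\Z)\cong\Z^5$, this surjection is an isomorphism.
\end{proof}

\subsubsection*{Identifying the sphere}

\begin{lem}\label{lem:null}
Each of the maps $\sigma_i:S^3\to M_0$ is null-homotopic in $W$.
\end{lem}
\begin{proof}
Over the side $E_i$ only $i$ and $i+1$ can be active. The variables $x_i$ and $x_{i+1}$ therefore enter (\ref{eq:W}) only through $h$, and $S^1_i\times S^1_{i+1}$ acts on the whole part of $W$ that lies over $E_i$.

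Write $b=p_i+\lambda d_i$ with $0\leq\lambda\leq2$. Choose solutions $x_{i+2},x_{i+3},x_{i+4}$ of the three inactive equations that depend continuously on $\lambda$ and satisfy $u_i(\theta_i)=d_i$ and $u_{i+1}(\theta_{i+1})=-d_i$. Fix $\xi_\pm\in\C^2$ with $h(\xi_\pm)=\pm d_i$. For $0\leq t\leq1$ and $t\leq\lambda\leq2-t$, the remaining two equations are solved by
\begin{align*}
x_i=\sqrt{\lambda-t\phi_i(b)}\ \xi_+,\qquad x_{i+1}=\sqrt{2-\lambda-t\phi_{i+1}(b)}\ \xi_-.
\end{align*}
For each $t\in[0,1]$ this is a path $c_t$ in $W$ that starts at a point with $x_i=0$ and ends at a point with $x_{i+1}=0$. Sweeping $c_t$ by $S^1_i\times S^1_{i+1}$ gives a continuous family of maps $S^3\to W$. For $t=0$ we get $\sigma_i$. For $t=1$ the path is a single point with $x_i=x_{i+1}=0$, and the map is constant.
\end{proof}

\begin{prop}\label{prop:sphere}
The manifold $M_\tau$ is diffeomorphic to the standard seven-sphere.
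\end{prop}
\begin{proof}
Let $U$ be the boundary connected sum of five copies of $S^3\times D^5$. By Lem.\ref{lem:bottom} we can identify $\del U$ with $M_0$, and the classes of the $\sigma_i$ generate $H_3(U;\Z)\cong\Z^5$. Put $\Delta:=U\cup_{M_0}W$.

By Lem.\ref{lem:morse}, $\Delta$ is obtained from $U$ by attaching five handles of index four. It is therefore homotopy equivalent to a complex with one $0$-cell, five $3$-cells and five $4$-cells. Lem.\ref{lem:null} gives $H_3(\Delta;\Z)=0$. So the cellular boundary map $\Z^5\to\Z^5$ is surjective, hence bijective, and $\Delta$ is contractible.

Seen from either end, $W$ has only handles of index four. Consequently $\pi_1(M_\tau)\cong\pi_1(W)\cong\pi_1(M_0)=1$. By Smale's $h$-cobordism theorem, a compact contractible smooth manifold of dimension at least six with simply connected boundary is diffeomorphic to a disc \cite[\S9]{Milnor}. Hence $\Delta\cong D^8$ and $M_\tau=\del\Delta\cong S^7$.
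\end{proof}

\noindent\textsl{Proof of Thm.\ref{thm:main}.} By Lem.\ref{lem:top}, $f:M_\tau\to S^3$ is a nodal torus fibration of rank four whose link has five components. Statement 1) for $M_\tau$ follows from the description of the critical set in Ex.\ref{ex:model}. Thm.\ref{thm:criterion} with $r=4$ gives an analytic structure on $M_\tau$ for which $f$ is analytic, together with vector fields satisfying 2) and 3). By Prop.\ref{prop:sphere} and Thm.\ref{thm:CG} this analytic manifold is analytically diffeomorphic to the round $S^7$, and we transport $f$ and the vector fields along such a diffeomorphism. \qed

\appendix

\section{Appendix}

We prove the uniqueness statement that was used in Lem.\ref{lem:bottom}.

\begin{prop}\label{prop:unique}
Any two pentagonal manifolds are equivariantly diffeomorphic.
\end{prop}
\begin{proof}
Let $X$ be pentagonal. Remove the interiors of five disjoint tubes $T\times_{S^1_i}D^4$ around the orbits $O_i$. What remains is a principal $T$-bundle over a compact smooth three-manifold $Q$. The $i$-th boundary component of $Q$ is identified with $S^3/S^1=S^2$ by the Hopf map. Attaching standard balls along these identifications gives a closed smooth three-manifold $\widehat Q$ that is homeomorphic to $X/T$. Since smooth structures in dimension three are unique \cite{Munkres}, $\widehat Q$ is diffeomorphic to $S^3$.

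Let $v_i$ be the element of the integral lattice $\Z^5/\Z(1,\ldots,1)$ of $T$ that generates $S^1_i$. Orient $S^2$ so that the bundle $T\times_{S^1_i}S^3\to S^2$ has Chern class $v_i$. This orientation is the same for all $i$. Given an orientation of $Q$, the Chern class of the bundle over $Q$ takes the value $\epsilon_iv_i$ on the $i$-th boundary component, where $\epsilon_i=\pm1$ compares the boundary orientation with that of $S^2$. These values add up to zero. The only relations among the $v_i$ are the multiples of $\sum v_i=0$, so all $\epsilon_i$ are equal. We orient $Q$ so that they are $+1$.

Let $X'$ be a second pentagonal manifold, with corresponding data $Q'$ and $\widehat{Q'}$. The five balls are embedded in the oriented spheres $\widehat Q$ and $\widehat{Q'}$ with the same orientations. By the disc theorem \cite{Palais} there is a diffeomorphism $Q\to Q'$ that respects the identifications of the boundary components with $S^2$. It preserves the Chern classes, because $H^2(Q;\Z)\to H^2(\del Q;\Z)$ is injective. It therefore lifts to an isomorphism of principal bundles.

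On each boundary component this lift differs from the identification of the tubes by a map $S^2\to T$. Such a map is null-homotopic, so we can remove the difference by a gauge transformation supported in a collar. The bundle isomorphism and the identifications of the tubes now agree on the boundary. By the uniqueness of invariant collars they can be combined to an equivariant diffeomorphism $X\to X'$.
\end{proof}

\end{document}
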